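# Global well-posedness of the 3D compressible Navier–Stokes equations in the full critical $L^p$ framework

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the barotropic compressible Navier–Stokes equations on $\mathbb R^3$ are globally well-posed for small data $\rho_0-1\in \dot B^{3/p-1}_{p,1}\cap\dot B^{3/p}_{p,1}$, $u_0\in\dot B^{3/p-1}_{p,1}$, for every $2\le p<6$. This was known only for $p=2$. Earlier extensions required the low frequencies to lie in an $L^2$-based space or in a space strictly smaller than the critical one. The range $p<6$ is optimal.

## 1. Introduction

Consider, on $\mathbb R^3$,
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\mathsf p(\rho)=\mathcal Au. \tag{1.1}$$
Here $\mathcal A=\nu\Delta+\nu'\nabla\operatorname{div}$ with $\nu>0$ and $\nu+\nu'>0$, and $\mathsf p$ is smooth with $\mathsf p'(1)>0$. Put $a=\rho-1$ and
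$$\mathbb X_p=\dot B^{3/p}_{p,1}\times\dot B^{3/p-1}_{p,1},\qquad E_p(T)=\{(a,u)\in C([0,T];\mathbb X_p):\ u\in L^1(0,T;\dot B^{3/p+1}_{p,1})\}.$$

### Known results

For $1<p<6$, data in $\mathbb X_p$ with $\inf\rho_0>0$ generate a unique solution in $E_p(T)$ for some $T>0$ [D2]. The solution map is continuous on a neighbourhood of each such datum, with a common existence time [GYZ, DLLY]. The problem is ill-posed for $p\ge6$ [CMZ2, IO].

Danchin [D1] proved global existence for small data in $(\dot B^{1/2}_{2,1}\cap\dot B^{3/2}_{2,1})\times\dot B^{1/2}_{2,1}$. The extensions to $p>2$ assume smallness in $\mathbb X_p$. They also assume that the low frequencies of $a_0$, and of $u_0$ or $\rho_0u_0$, are small in a space $\dot B^\sigma_{q,1}$:

| Reference | Low frequencies | High frequencies |
|---|---|---|
| Charve–Danchin [CD], Chen–Miao–Zhang [CMZ1], Haspot [H] | $q=2$, $\sigma=\frac12$ | $p\le4$ |
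| Guo–Song–Yang [GSY] | suitable $2\le q<5$, $\sigma=\frac7q-3$ | $q\le p<6$ |
| Chen–Guo [CG] | suitable $2\le q<\frac92$, $\sigma<\frac9{2q}-2$ | $q\le p<6$ |

For $q>2$ these indices lie strictly below the critical index $\frac3q-1$. Fang–Zhang–Zi [FZZ] allow a large potential part, again with $L^2$-based low frequencies.

The obstruction is that low frequencies are sound waves, and the wave group loses regularity in $L^p$. For $p>2$ even the linearized flow is not uniformly bounded in the critical norm (see [CG, §1.2] and [A, §3.2]).

### The result

**Theorem.** *Let $2\le p<6$. There are $\varepsilon_0,C>0$ such that, if*
$$\varepsilon:=\|a_0\|_{\dot B^{3/p-1}_{p,1}\cap\dot B^{3/p}_{p,1}}+\|u_0\|_{\dot B^{3/p-1}_{p,1}}\le\varepsilon_0,$$
*then (1.1) has a unique global solution belonging to $E_p(T)$ for all $T$. It depends continuously on the data in each $E_p(T)$, and*
$$\|a(t)\|_{L^\infty}+\int_t^{t+1}\|u\|_{W^{1,\infty}}\,d\tau\le C\varepsilon(1+t)^{-1/9}.$$

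By Bernstein's inequality, each hypothesis in the table implies ours.

For $\rho_0\equiv1$ the only hypothesis is that $u_0$ be small in $\dot B^{3/p-1}_{p,1}$, as in the incompressible theorem of Cannone and Planchon [C, P]. By scaling, one smallness constant then works for every Mach number.

### Method

At times $t\sim T$ we split the acoustic field into a superposition of free waves with $L^4$ or $L^p$ data, and a remainder measured in $L^2$ on cubes of side $T$. Resonant sound waves are almost parallel, and decoupling [BD] controls their interactions for $p<6$. The action of sound on vorticity is a time derivative up to small errors. Frequencies well above $T^{-1/2}$ are handled by an energy estimate in which the acoustic gradient is controlled through its oscillation. We never bound $\int_0^\infty\|\nabla u\|_{L^\infty}dt$.

Several tools come from earlier work. The momentum formulation at low frequency is from [HZ, GSY]. Local smoothing was first applied to (1.1) in [CG]. We also use the effective velocity of [H], variation norms as in [HHK], and frequency-dependent time intervals as in [IKT].

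## 2. Conventions and local theory

After rescaling, $\mathsf p'(1)=1$ and $\nu+\nu'=2$. Let $\mathbb P$ be the Leray projector and $\mathbb Q=I-\mathbb P$. We write pairs as $y=(y^0,y')\in\mathbb R\times\mathbb R^3$ and identify a vector field $v$ with $(0,v)$. Then $U=(a,u)$ solves $\partial_tU=\mathcal LU+\mathcal G(U)$, where
$$\mathcal LU=\mathcal HU+(0,\mathcal Au),\qquad \mathcal HU=-(\operatorname{div}u,\nabla a),$$
$$\mathcal G(U)=-\big(\operatorname{div}(au),\ u\cdot\nabla u+\nabla K(a)+b(a)\mathcal Au\big).$$
Here $b(a)=a/(1+a)$ and $K(a)=\frac\kappa2a^2+O(a^3)$.

The multiplier $P_{\le\mu}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le\mu$ and to $0$ for $|\xi|\ge2\mu$. Put $P_\mu=P_{\le\mu}-P_{\le\mu/2}$ and $f_\mu=P_\mu f$, and let $\tilde P_\mu$ be a fattened version of $P_\mu$. Frequency sums are dyadic. We write $L^qL^r$ for $L^q_tL^r_x$.

**Lemma 2.1.** *Let $2\le q\le p<6$, and let $U$ be a maximal $E_q$ solution on $[0,T_{\max})$. As long as $\|a\|_{\dot B^{3/p}_{p,1}}$ stays below a small constant,*
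$$\|U\|_{E_q(t)}\le C\|U(0)\|_{\mathbb X_q}\exp\Big(C\int_0^t\big(1+\|u\|_{\dot B^{3/p+1}_{p,1}}+\|u\|^2_{\dot B^{3/p}_{p,1}}\big)d\tau\Big).$$
*If this smallness persists and $T_{\max}<\infty$, then the integral diverges at $T_{\max}$.*

*Proof.* Bony's decomposition gives
$$\|f\nabla g\|_{\dot B^{3/q-1}_{q,1}}\lesssim\|f\|_{\dot B^{3/p}_{p,1}}\|g\|_{\dot B^{3/q}_{q,1}}+\|f\|_{\dot B^{3/q}_{q,1}}\|g\|_\infty.$$
Apply this to $u\cdot\nabla u$ and $b(a)\mathcal Au$. The standard transport, heat and composition estimates [BCD, Ch. 2–3], interpolation and Gronwall's lemma then give the bound.

These estimates hold with the time supremum inside the dyadic sum. So if the integral stays finite, $U(t)$ converges in $\mathbb X_q$ as $t\uparrow T_{\max}$, and the solution can be continued. ∎

Until §9 we assume $5\le p<6$ and set
$$s=\tfrac3p=\tfrac12+2\delta,\qquad 0<\delta\le\tfrac1{20}.$$
We choose $\eta>0$ to be a small absolute multiple of $\delta$, then a large dyadic $T_0$, and finally $\varepsilon_0$. The parameter $T\ge T_0$ is dyadic. Implicit constants may depend on $p$ and $\eta$, but not on $T$, $T_0$ or $\varepsilon$. We write
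$$f\lessapprox g\quad\text{if}\quad f\lesssim T^{C\eta}g\ \text{ with an absolute constant }C.$$

Let $B^\sigma=B^\sigma_{p,1}$ be the inhomogeneous Besov space. Since $2s>1$, for $\sigma\in\{s-1,s\}$ we have
$$\|fg\|_{B^\sigma}\lesssim\min(\|f\|_{B^s},\|f\|_{W^{1,\infty}})\|g\|_{B^\sigma},\qquad \|\Pi(fg)\|_3\lesssim\|f\|_{B^s}\|g\|_{B^{s-1}}, \tag{2.1}$$
where $\Pi=P_{\le1/4}$. With time norms over $[t-1,t]$, put
$$\|U\|_{Y(t)}=\|a\|_{L^\infty B^s}+\|u\|_{L^\infty B^{s-1}\cap L^1B^{s+1}}.$$

For small $\varepsilon$, Lemma 2.1 and a continuity argument give $T_{\max}>T_0$ and $\|U\|_{E_p(T_0)}\le C(T_0)\varepsilon$. The mass equation gives $a\in C([0,T_{\max});\dot B^{s-1}_{p,1})$. Hence $\|U\|_{Y(t)}$ is finite, and it is at most $C(T_0)\varepsilon$ for $1\le t\le T_0$.

On pairs with $y'=\mathbb Qy'$ and frequencies $|\xi|\le\frac12$,
$$e^{t\mathcal L}=\sum_\pm e^{tl_\pm(D)}\pi_\pm(D),\qquad l_\pm=-|\xi|^2\pm i|\xi|\sqrt{1-|\xi|^2},$$
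where $\pi_\pm$ are symbols of order zero. Write $e^{tl_\pm(D)}=e^{\pm it|D|}k_\pm(t)$. Since $l_\pm\mp i|\xi|$ is a symbol of order two with real part $-|\xi|^2$,
$$\|\text{kernel of }\partial_t^jk_\pm(t)\tilde P_\mu\|_{L^1}\lesssim\mu^{2j}e^{-ct\mu^2}\qquad(j=0,1,\ \ \mu\ll1). \tag{2.2}$$

## 3. Function spaces

Let $\operatorname{Var}_\sigma(f;J)$ be the supremum of $(\sum_j\|f(t_{j+1})-f(t_j)\|^\sigma)^{1/\sigma}$ over partitions of $J$. For $L^2$-valued functions and $\iota\in\{+1,-1,0\}$ define
$$\|y\|_{S_\iota(J)}=\sup_J\|y\|_2+\operatorname{Var}_2(e^{-\iota it|D|}y;J),\qquad \|G\|_{N^\sigma_\iota(J)}=\operatorname{Var}_\sigma\Big(\int^te^{-\iota i\tau|D|}G\,d\tau;J\Big).$$
Put $N_\iota=N^2_\iota$. Clearly $\|G\|_{N_\iota}\le\|G\|_{L^1L^2}$.

If $y$ is continuous in time, has frequency $\sim\mu\le1$, and $|J|\le T$, then
$$\|y\|_{L^4L^4}\lesssim\mu^{1/2}\|y\|_{S_\pm},\qquad\|y\|_{L^2L^\infty}\lessapprox\mu\|y\|_{S_\pm}. \tag{3.1}$$
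These are the Strichartz estimates with exponents $(4,4)$ and $(2+\eta,\infty)$, transferred by the embedding $V^2\subset U^r$ for $r>2$ [HHK, §2].

Plancherel's theorem in time and the Stein–Tomas theorem for the sphere give
$$\|e^{\pm it|D|}\tilde P_\mu\phi\|_{L^4_xL^2_t}\lesssim\mu^{1/4}\|\phi\|_2,\qquad\|\tilde P_\mu G\|_{N_\pm}\lesssim\mu^{1/4}\|G\|_{L^{4/3}_xL^2_t}. \tag{3.2}$$
The second bound follows from the first by duality on each interval of a partition and Minkowski's inequality.

Fix a real Schwartz function $\chi$ with $\int\chi^2=1$ and $\hat\chi$ supported in $|\xi|\le10^{-2}$. Put $\chi_z=\chi^T_z=\chi((\cdot-z)/T)$. For a space-time norm $\mathcal X$ define
$$\|G\|_{\ell^r\mathcal X}=\|G\|_{\ell^r_T\mathcal X}=\big\|\,\|\chi_zG\|_{\mathcal X}\big\|_{L^r(dz/T^3)}.$$
For mixed Lebesgue norms this is equivalent to the $\ell^r$ sum of the norms over a grid of spatial cubes of side $T$. We abbreviate $\ell^6L^4_{t,x}$ to $\ell^6L^4$.

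These norms are translation invariant, so convolution with an $L^1$ kernel is bounded on them. Writing $P_\mu$ as an average of translations gives, for $\mu\ge1/T$,
$$\|P_\mu G\|_{\ell^r\mathcal X}\lesssim\big\|\,\|\tilde P_\mu(\chi_zG)\|_{\mathcal X}\big\|_{L^r(dz/T^3)}. \tag{3.3}$$

**Lemma 3.1.**

*(a) Let $m(x)$ have Fourier support in $|\xi|\lesssim1/T$, and let $|J|\le T$. Then $\|m\cdot G\|_{N_\iota(J)}\lesssim\|m\|_\infty\|G\|_{N_\iota(J)}$. Here $m$ and $G$ may take values in a Hilbert space.*

*(b) If $|J|\le T_1\le T$, then $\|G\|_{\ell^3_TN_\iota(J)}\lesssim(T/T_1)^{1/2}\|G\|_{\ell^3_{T_1}N_\iota(J)}$.*

*(c) Let $G\in L^1L^3$ have the Fourier support of $P_\mu$, where $1/T\le\mu\ll1$. If $\partial_ty=l_\pm(D)y+G$ and $y(0)=0$, then $\|y\|_{\ell^3S_\pm([0,T])}\lesssim\|G\|_{\ell^3N_\pm([0,T])}$.*

*Proof.* (a) Cutting frequency space into cubes of side $1/T$ gives $\|[|D|,m]\|_{2\to2}\lesssim\|m\|_\infty/T$. So $e^{-\iota it|D|}me^{\iota it|D|}$ is Lipschitz in $t$ with this constant. Integrate by parts on each interval of a partition.

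(b) Write
$$\chi^T_zG=\int(\chi^T_z\chi^{T_1}_{z'})(\chi^{T_1}_{z'}G)\,\frac{dz'}{T_1^3}.$$
Move a weight $\langle(z-z')/T\rangle^{10}$ between the two factors, and apply (a) at scale $T_1$ with the Hilbert space $L^2(dz'/T_1^3)$. This gives
$$\|\chi^T_zG\|^2_{N_\iota}\lesssim\int\langle(z-z')/T\rangle^{-20}\|\chi^{T_1}_{z'}G\|^2_{N_\iota}\frac{dz'}{T_1^3}.$$
Young's convolution inequality in $L^{3/2}$ finishes the proof.

(c) On $J=[t_0,t_1]$ let $\gamma(t)=\int_{t_0}^te^{\mp i\tau|D|}G\,d\tau$, extended by zero to $t<t_0$. Then
$$e^{\mp it|D|}y(t)=k_\pm(t-t_0)e^{\mp it_0|D|}y(t_0)+\gamma(t)+\int_0^\infty k_\pm'(\tau)\gamma(t-\tau)\,d\tau.$$
By (2.2), $\|y\|_{S_\pm(J)}\lesssim\|y(t_0)\|_2+\|G\|_{N_\pm(J)}$.

Apply this to $\chi_zy$. The kernel $\mathsf k$ of $l_\pm(D)\tilde P_\mu$ satisfies $\int|x||\mathsf k|\,dx\lesssim1$. So the commutator with $\chi_z$ contributes at most $C|J|T^{-1}\|y\|_{\ell^3S_\pm(J)}$. This quantity is finite because $y\in W^{1,1}_tL^3$. Absorb it on intervals of length $cT$ and iterate. ∎

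## 4. Free waves with $L^r$ data

For dyadic $\alpha\le1$, take a smooth partition of unity on the sphere into caps $\theta$ of size $\alpha$, trivial when $\alpha=1$. Let $u_\theta$ be the corresponding angular Fourier pieces of $u$.

We use the cone decoupling theorem [BD, Theorem 1.2]. It states that if $u$ has Fourier support within $O(1/R)$ of $\{(|\xi|,\xi):|\xi|\sim1\}\subset\mathbb R^{1+3}$, then
$$\|u\|_4\lesssim_\eta R^\eta\Big(\sum_\vartheta\|u_\vartheta\|_4^2\Big)^{1/2},$$
where $\vartheta$ runs over caps of size $R^{-1/2}$.

**Lemma 4.1.** *Let $u=e^{\pm it|D|}f$ have frequency $\sim\mu\in[1/T,1]$. For $\alpha\gtrsim(\mu T)^{-1/2}$ and $4\le r\le\infty$,*
$$\big\|\,\|u_\theta\|_{L^r([-T,T]\times\mathbb R^3)}\big\|_{\ell^r_\theta}\lessapprox T^{1/r}(\alpha^2\mu T)^{1-3/r}\|f\|_r. \tag{4.1}$$
*Also $\|u(t)\|_r\lesssim(\mu T)^{1-2/r}\|f\|_r$ for $|t|\le T$.*

*Proof.* Rescale to frequency $1$ and time $R=\mu T$. On a cap $\vartheta$ of size $R^{-1/2}$, the propagator has a kernel of $L^1$ norm $O(\langle t/R\rangle^C)$ [SSS]. Each $\theta$ meets $O(\alpha^2R)$ such caps, which proves the case $r=\infty$.

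For $r=4$, multiply by a band-limited time cutoff at scale $R$. Decoupling and Hölder's inequality give
$$\sum_\theta\|u_\theta\|_4^4\lessapprox\alpha^2R\cdot R\sum_\vartheta\|f_\vartheta\|_4^4\lesssim\alpha^2R^2\|f\|_4^4.$$
The last step is interpolation between $L^2$ and $L^\infty$. Interpolating between $r=4$ and $r=\infty$ gives (4.1). The fixed-time bound follows by interpolating between $r=2$ and $r=\infty$. ∎

Applying (4.1) with $2^jT$ in place of $T$ extends it to all $t\in\mathbb R$ with the weight $\langle t/T\rangle^{-5}$.

An **atom** of frequency $\mu\in[1/T,1]$ and exponent $r\in\{4,p\}$ is a function
$$\mathfrak a=1_I(t)e^{\pm i(t-\tau)|D|}f,$$
where $I\subset[0,T]$ is an interval, $\tau\in[0,T]$, and $f\in L^r$ has frequency $\sim\mu$. Its **size** is $|\mathfrak a|=T^{3/4-3/r}\|f\|_r$.

**Localization.** For $|t|\le T$, the kernel of $\tilde P_\mu e^{it|D|}$ is $O(\langle x/T\rangle^{-L})$ for every $L$. So when estimating $\chi_z\mathfrak a$, or $\chi_zP_{\mu_3}(\mathfrak a_1\mathfrak a_2)$ with $\mu_3\ge1/T$, we may replace each $f$ by $\tilde P_\mu(1_{B(z,T^{1+\eta})}f)$.

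The error in $L^\infty(L^2\cap L^4)$ is $O(T^{-100})$ times the product of the weighted norms $\|\langle(\cdot-z)/T\rangle^{-10}f\|_4$. By Hölder's inequality, both this weighted norm and $\|f\|_{L^4(B(z,T^{1+\eta}))}$ have $L^6(dz/T^3)$ norm $\lessapprox|\mathfrak a|$. Thus global estimates in terms of $\|f\|_4$ give localized estimates in terms of $|\mathfrak a|$.

Lemma 4.1, localization and Bernstein's inequality give
$$\begin{gathered}\|\mathfrak a\|_{\ell^6L^4}\lessapprox\mu^{1/4}T^{1/2}|\mathfrak a|,\qquad\|\mathfrak a\|_{L^4L^6}\lessapprox\mu^{1/2}T^{1/2}|\mathfrak a|,\\ \mu^s\|\mathfrak a\|_{L^\infty L^p}\lesssim\mu^{5/4}T^{1/2}|\mathfrak a|.\end{gathered} \tag{4.2}$$

**Lemma 4.2.** *Let $\mu_1,\mu_2,\mu_3\in[1/T,1]$ have minimum $\mu_{\min}$.*

*(a) For atoms $\mathfrak a_1,\mathfrak a_2$ of frequencies $\mu_1,\mu_2$,*
$$\|P_{\mu_3}(\mathfrak a_1\mathfrak a_2)\|_{\ell^3N_\pm}\lessapprox T(\mu_1\mu_2)^{1/4}\mu_{\min}^{-1/2}|\mathfrak a_1||\mathfrak a_2|.$$

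*(b) For each atom $\mathfrak a$ of frequency $\mu_1$ there is a function $h(t)\ge\|\mathfrak a(t)\|_\infty$ with $\|h\|_{L^4}\lessapprox\mu_1T^{1/2}|\mathfrak a|$ and the following property. For every interval $J$ and all $\phi_j$ of frequency $\sim\mu_j$,*
$$\Big|\int_J\!\int\mathfrak a\;e^{\iota_2it|D|}\phi_2\;e^{\iota_3it|D|}\phi_3\,dx\,dt\Big|\lessapprox\mu_{\min}^{-1/2}\|h\|_{L^2(J)}\|\phi_2\|_2\|\phi_3\|_2,$$
*provided that $\iota_2\iota_3\ne0$, or $\mu_1\ll\min(\mu_2,\mu_3)$, or $\mathfrak a$ has exponent $4$.*

*Proof.* Intersect $J$ with the intervals of the atoms. In both parts we must then bound $\int_J\int u_1u_2u_3$, where $J\subset[0,T]$ and $u_j$ is a free wave of sign $\iota_j$.

A Littlewood–Paley decomposition in time gives $1_J=\sum_d\psi_d$, where $d=2^j/|J|$ with $j\ge0$, and
$$\operatorname{supp}\hat\psi_d\subset[-2d,2d],\qquad|\psi_d(t)|\lesssim\langle t/T\rangle^{-20}\sum_{e\in\partial J}\langle d(t-e)\rangle^{-2}.$$
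Put $\tau_j=\iota_j|\xi_j|$. Only frequencies with $\sum\xi_j=0$ and $|\sum\tau_j|\le2d$ contribute to the term with $\psi_d$.

Suppose first that no $\iota_j$ vanishes, and put $\omega_j=\xi_j/\tau_j$. If $d\le\mu_{\min}$, then
$$|\tau_1\tau_2|\,|\omega_1-\omega_2|^2=|(\tau_1+\tau_2)^2-\tau_3^2|\lesssim d\mu_3,$$
and likewise for the other pairs. Thus the three directions lie within $O(\alpha_d)$ of each other, where $\alpha_d$ is dyadic and
$$\alpha_d\sim\min\big(1,(d/\mu_{\min})^{1/2}\big)\gtrsim(\mu_{\min}T)^{-1/2}.$$

Let $\mathcal C_\alpha(t)$ be the sum of $|\int u_{1,\theta_1}u_{2,\theta_2}u_{3,\theta_3}dx|$ over triples of $\alpha$-caps for which the caps $\iota_j\theta_j$ are $O(\alpha)$-close. Put
$$h_0=\langle t/T\rangle^{-20}\sum_{\alpha\gtrsim(\mu_{\min}T)^{-1/2}}\alpha^{-1}\mathcal C_\alpha.$$
Let $\mathrm M$ be the Hardy–Littlewood maximal operator. For $|t'-e|\le1/d$ we have $\int\langle d(t-e)\rangle^{-2}h_0\,dt\lesssim d^{-1}\mathrm Mh_0(t')$. Averaging over such $t'\in J$ gives
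$$\Big|\int_J\!\int u_1u_2u_3\Big|\lesssim\sum_d\alpha_dd^{-1/2}\|\mathrm Mh_0\|_{L^2(J)}\lessapprox\mu_{\min}^{-1/2}\|\mathrm Mh_0\|_{L^2(J)}. \tag{4.3}$$

For (a), use $\mathcal C_\alpha\lesssim\|u_{1,\theta}\|_{\ell^4_\theta L^4_x}\|u_{2,\theta}\|_{\ell^4_\theta L^4_x}\|u_3\|_2$. By (4.1),
$$\alpha^{-1}\Big\|\langle t/T\rangle^{-20}\|u_{1,\theta}\|_{\ell^4_\theta L^4_x}\|u_{2,\theta}\|_{\ell^4_\theta L^4_x}\Big\|_{L^2_t}\lessapprox T(\mu_1\mu_2)^{1/4}\|f_1\|_4\|f_2\|_4.$$
Take the supremum over $\|u_3\|_2=1$ in (4.3), and square-sum over the intervals of a partition. This proves the global $N_\pm$ bound. Localization and Lemma 3.1(a) give (a).

For (b), use $\mathcal C_\alpha\lesssim\sup_\theta\|u_{1,\theta}\|_\infty\|\phi_2\|_2\|\phi_3\|_2$. Bernstein's inequality on a sector costs $(\mu_1^3\alpha^2)^{1/r}$. So (4.1) and Hölder's inequality in time give
$$\alpha^{-1}\Big\|\langle t/T\rangle^{-20}\sup_\theta\|u_{1,\theta}\|_\infty\Big\|_{L^4_t}\lessapprox\alpha^{1-4/r}\mu_1T^{1/2}|\mathfrak a|.$$
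Take $h$ to be a constant multiple of the maximal function of the sum of these functions over $\alpha\gtrsim(\mu_1T)^{-1/2}$.

It remains to treat, say, $\iota_2=0$. If $\iota_3=0$ or $\mu_3\gg\mu_1$, then $|\sum\tau_j|\gtrsim\mu_{\min}$. Only terms with $\alpha_d\sim1$ occur, so (4.3) still holds. Otherwise $r=4$ and $\mu_3\lesssim\mu_1$, and (3.2) bounds the integral by
$$C\mu_1^{1/4}\|\mathfrak a\|_{L^2(J)L^4}\|\phi_2\|_2\|\phi_3\|_2.$$
It therefore suffices to add $\mu_1^{3/4}\|\mathfrak a(t)\|_4$ to $h$ when $r=4$, which (4.1) permits. ∎

## 5. The bootstrap

### Set-up

Let
$$v=\mathbb Pu,\qquad V=\Pi e^{\nu t\Delta}\mathbb Pu_0,\qquad w=\Pi v-V,\qquad\Phi=(a,\mathbb Q(\rho u)).$$
The product law gives $\|\Phi_\mu(0)\|_p\lesssim\varepsilon\mu^{1-s}$. From (1.1),
$$\partial_t\Phi=\mathcal L\Phi+\mathcal D\Xi,\qquad\mathcal D\Xi=(0,\mathbb Q\operatorname{div}\Xi),$$
where
$$\Xi=\Sigma(U)-2\operatorname{div}(au)\,\mathrm{Id},\qquad\Sigma(U)=-\rho u\otimes u-(\mathsf p(\rho)-\mathsf p(1)-a)\,\mathrm{Id}.$$
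Let $\Sigma_2$ be the symmetric bilinear form giving the quadratic part of $\Sigma$.

For dyadic $T>T_0$, let $\Lambda=\Lambda_T$ be the largest dyadic number not exceeding $T^{-1/2+\eta}$. When $T$ is fixed, write
$$\underline f=P_{\le\Lambda}f,\qquad\overline f=f-\underline f.$$

We split $\underline V$ according to its amplitude. Let $V^*(x)=\sup_{T/2\le t\le T}|\underline V(t,x)|$. Since $\|\partial_t^jV\|_6\lesssim\varepsilon t^{-1/4-j}$, we have $\|V^*\|_6\lesssim\varepsilon T^{-1/4}$. On each grid cube $Q$ of side $T$ put
$$V^{\rm sm}=\underline V\,1_{\{V^*\le T^{-3/8-\delta/8}\|V^*\|_{L^6(Q)}\}},\qquad V^{\rm big}=\underline V-V^{\rm sm}.$$
By Chebyshev's inequality, on $[T/2,T]$,
$$\|V^{\rm sm}\|_{\ell^6L^\infty_{t,x}}\lesssim\varepsilon T^{-5/8-\delta/8},\qquad\|V^{\rm big}\|_{\ell^6L^2_xL^\infty_t}\lesssim\varepsilon T^{1/2+\delta/4}. \tag{5.1}$$

Define $H=0$ on $[0,T_0]$, and
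$$H=\Sigma(\underline U)-2\Sigma_2(V^{\rm sm},\underline\Phi)\ \text{ on }(T/2,T],\qquad F=\Pi(\Xi-H).$$

Fix $t_*\in[T_0,T_{\max})$. For dyadic $T$ with $T_0<T<2t_*$ put
$$I_T=[T/2,\min(T,t_*)],\qquad J_T=[T/4,\min(T,t_*)].$$
Let $X=X(t_*)$ be the least number $\ge\varepsilon$ such that the following hold for all $t\le t_*$ and all such $T$:

- **(B1)** $\|a(t)\|_{\dot B^s_{p,1}}\le X$.
- **(B2)** $\int_0^t\|F\|_4\,d\tau\le X\langle t\rangle^{1/2-\delta}$ and $\int_0^t\|\Pi\Xi\|_3\,d\tau\le X\langle t\rangle$.
- **(B3)** $\mu^{1/2}\|P_\mu H\|_{\ell^3_TN_\pm(I_T)}\le XT^{3/4-\delta/2}$ for all $\mu\le\Lambda_T$ and both signs.
- **(B4)** $\|w(t)\|_3+\langle t\rangle^{1/4}\|w(t)\|_6\le X$.
- **(B5)** $\|P_{>\Lambda_*(t)}U\|_{Y(t)}\le Xt^{-10}$ for $t\ge1$, where $\Lambda_*(t)=t^{-1/2+\eta}/8$.

By (2.1), the functions $\Pi\mathcal G(U)$, $\Pi\Xi$ and $H$ belong to $L^1_{\rm loc}L^3$. Hence $X$ is finite and continuous in $t_*$. By §2, $X(T_0)\le C(T_0)\varepsilon$.

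**Proposition 5.1.** *There are $c,C>0$, independent of the large number $T_0$, such that $X\le c$ implies*
$$X\le C(T_0)\varepsilon+CX^2+CT_0^{-1/9}X.$$

The proof occupies the rest of this section and §§6–8.

### Consequences of the hypotheses

In this subsection all time norms are over $J_T$. By (B4), (B5) and the heat estimates,
$$\|\underline v\|_{L^\infty L^6}\lesssim XT^{-1/4},\qquad\|\overline U\|_{Y(t)}\lesssim XT^{-10}\quad(t\in J_T). \tag{5.2}$$

Write $\underline\Phi=A+W+Z$, where $Z=P_{\le1/T}\Phi$, and $A$ and $W$ are the sums over $1/T<\mu\le\Lambda$ of
$$A^\mu=e^{t\mathcal L}\Phi_\mu(0)+\int_0^te^{(t-\tau)\mathcal L}\mathcal DF_\mu\,d\tau,\qquad W^\mu=\int_0^te^{(t-\tau)\mathcal L}\mathcal DH_\mu\,d\tau.$$
The density component of $A$ satisfies $\partial_tA^0=-\operatorname{div}A'$.

**The term $A$.** We have
$$1_{t\ge\tau}k_\pm(t-\tau)=-\int_0^\infty1_{[\tau,\tau+\tau']}(t)\,k_\pm'(\tau')\,d\tau'.$$
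By (2.2), $A^\mu$ is therefore a superposition of atoms on $J_T$. The data give atoms of exponent $p$ and total size
$$\lesssim XT^{-\delta}(\mu T^{1/2})^{1-s}e^{-cT\mu^2}, \tag{5.3}$$
since only $\tau'\ge T/4$ contributes. By (B2), $F$ gives atoms of exponent $4$ and total size $\lesssim XT^{-\delta}\mu T^{1/2}$. As $\mu T^{1/2}\le T^\eta$,
$$A^\mu\text{ has total size }\lessapprox X\mu^{1/4}T^{1/8-\delta}. \tag{5.4}$$

**The term $W$.** Let $W^\mu_\pm=\pi_\pm(D)W^\mu$. Lemma 3.1(b), (c) and (B3) give
$$\|W^\mu_\pm\|_{\ell^3S_\pm}\lesssim X\mu^{1/2}\sum_{T_0<T_1\le T}(T/T_1)^{1/2}T_1^{3/4-\delta/2}\lesssim X\mu^{1/2}T^{3/4-\delta/2}. \tag{5.5}$$

**The term $Z$.** For $\mu\le1/T$ and $t\le T$, the operator $e^{t\mathcal L}P_\mu$ is uniformly bounded on $L^p$. So (B2) gives
$$\|Z\|_{L^\infty L^p}\lesssim X\sum_{\mu\le1/T}(\mu^{1-s}+\mu^{2-s}T)\lesssim XT^{s-1}. \tag{5.6}$$

Combine these bounds with (3.1), (4.2), $\|V(t)\|_p\lesssim\varepsilon t^{-1/4+\delta}$ and $\|w(t)\|_4\lesssim Xt^{-1/8}$. We obtain
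$$\begin{aligned}\|A\|_{\ell^6L^4}&\lessapprox XT^{3/8-\delta},&\|(W,\underline V)\|_{\ell^6L^4}&\lessapprox XT^{1/4-\delta/2},\\ \|(Z,\underline w)\|_{\ell^6L^4}&\lesssim XT^{1/8},&\|W\|_{\ell^\infty L^2L^\infty}&\lessapprox XT^{-\delta/2}.\end{aligned} \tag{5.7}$$
For $1/T<\mu\le\Lambda$ we also obtain
$$\|\Phi_\mu\|_{L^4L^6}\lessapprox X\mu^{1/2}T^{1/2-\delta},\qquad\mu^s\|\Phi_\mu\|_{L^\infty L^p}\lessapprox X\mu^{3/2}T^{5/8}. \tag{5.8}$$

To return to $U$, write
$$\underline U=\Psi+\Gamma,\qquad\Psi=\underline\Phi+\underline v,\qquad\Gamma=-P_{\le\Lambda}\mathbb Q(au).$$
By (B1), (2.1) and (5.2), $\|\Gamma(t)\|_r\lesssim X\|\underline u(t)\|_r+X^2T^{-10}$ for $r\in\{p,6\}$. The first term can be absorbed, so
$$\begin{gathered}\|(\underline U,\Psi)\|_{L^4L^6}\lessapprox XT^{1/4-\delta},\qquad\|\underline U\|_{L^\infty L^6}\lessapprox XT^{1/8},\\ \|\underline U\|_{L^\infty L^p}\lesssim XT.\end{gathered} \tag{5.9}$$
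Finally, $\|\Gamma\|_3\lesssim\|a\|_6\|\underline u\|_6+\|a\|_{B^s}\|\overline u\|_{B^{s-1}}$. Together with (5.8) and Bernstein's inequality this yields
$$\|\Gamma\|_{L^2L^3}\lessapprox X^2T^{1/2-2\delta},\qquad\|\underline U\|_{L^\infty W^{3,\infty}}+\|a\|_{L^\infty\dot B^s_{p,1}}\lesssim XT^{-1/9}. \tag{5.10}$$
The last bound improves (B1).

**Lemma 5.2.** *There are $\sigma\in(1,2)$ and $g\ge0$, with $\|g\|_{L^4}\lessapprox XT^{1/4-\delta}$, such that*
$$\|P_{\mu_3}(Ay)\|_{N^\sigma_{\iota_3}(J)}\le\Big(1+\frac\Lambda{\min(\mu_2,\mu_3)}\Big)^{1/2}\|g\|_{L^2(J)}\|y\|_{S_{\iota_2}(J)}.$$
*Here $J\subset J_T$ is an interval, $\mu_2,\mu_3\in[1/T,1]$, and $y$ has frequency $\sim\mu_2$. We assume that either $\iota_2\iota_3\neq0$ or $\mu_2,\mu_3\ge T^{-1/2+\eta/2}$.*

*Proof.* Let $g_0$ be the superposition of the functions $\mu_1^{-1/2}h$ from Lemma 4.2(b) over all atoms of $A$. For atoms of exponent $p$ with $\mu_1\ge T^{-1/2+\eta/4}$, use $T^{1/2}h$ instead. These atoms are negligible by (5.3), and we estimate them by Hölder's inequality alone. Lemma 4.2(b) applies to all the others. By (5.4), $\|g_0\|_4\lessapprox XT^{1/4-\delta}$.

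Let $L$ be the frequency factor in the statement. On $L^2$ functions of frequency $\sim\mu_2$, consider
$$M(t)=\int^te^{-\iota_3i\tau|D|}P_{\mu_3}A(\tau)e^{\iota_2i\tau|D|}\,d\tau.$$
In operator norm,
$$\operatorname{Var}_2(M;J)\lessapprox L\|g_0\|_{L^2(J)},\qquad\operatorname{Var}_1(M;J)\lesssim T^{1/2}\|g_0\|_{L^2(J)}.$$
Hence $\operatorname{Var}_\sigma(M;J)\lessapprox L\|g_0\|_{L^2(J)}$ for $1/\sigma=(1+\eta)/2$.

Since $1/\sigma+1/2>1$, Young's inequality for Stieltjes integrals [Y] gives
$$\operatorname{Var}_\sigma\Big(\int dM\,f\Big)\lesssim\operatorname{Var}_\sigma(M)\big(\sup\|f\|_2+\operatorname{Var}_2f\big).$$
Take $f=e^{-\iota_2it|D|}y$ and $g=C'T^{C\eta}g_0$. ∎

## 6. The acoustic sources

In this section time norms are over $I_T$.

**Improving (B2).** By (5.2) and (5.9), $\|U\|_{L^2L^6}\lessapprox XT^{1/2-\delta}$ and $\|\overline U\|_{L^2L^6}\lesssim XT^{-9}$. Hence $\|\Pi\Xi\|_{L^1L^3}\lessapprox X^2T^{1-2\delta}$.

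Up to an error $O(X^2T^{-8})$ in $L^1L^4$,
$$F=2\Pi\Sigma_2(V^{\rm sm},\underline\Phi)-2\operatorname{div}(\underline a\,\underline u)\,\mathrm{Id}.$$
By (5.1) and (5.7),
$$\|F\|_{L^1L^4}\lessapprox X^2\big(T^{3/4}T^{-5/8-\delta/8}T^{3/8-\delta}+\Lambda^{5/4}T\big)\lessapprox X^2T^{1/2-9\delta/8}.$$
Summing over $T$ gives (B2) with constant $C(T_0)\varepsilon+CX^2$.

**Improving (B3).** We have
$$H=\Sigma_2(\underline\Phi,\underline\Phi)+2\Sigma_2(V^{\rm big}+\underline w,\underline\Phi)+\Sigma_2(\underline v,\underline v)+H_3,$$
where $|H_3|\lesssim|\underline U|^3+|\Gamma|(|\underline U|+|\Psi|)$. We estimate $\mu^{1/2}\|P_\mu(\cdot)\|_{\ell^3N_\pm}$ for each term.

By (5.9) and (5.10), $H_3$ contributes at most $C\Lambda^{1/2}\|H_3\|_{L^1L^2}\lessapprox X^3T^{3/4-3\delta}$.

For products, Hölder's inequality gives
$$\mu^{1/2}\|P_\mu(f_1f_2)\|_{\ell^3N_\pm}\lesssim(\mu T)^{1/2}\|f_1\|_{\ell^6L^4}\|f_2\|_{\ell^6L^4}.$$
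If $\mu\le1/T$, then by (5.7) this bounds every product by $\lessapprox X^2T^{3/4-\delta}$. If $1/T<\mu\le\Lambda$, it gives the same bound for all products except $AA$, $AW$ and $V^{\rm big}\underline\Phi$. We treat these three in turn.

*The term $AA$.* Lemma 4.2(a) and (5.4) give
$$\lessapprox X^2T^{5/4-2\delta}\sum_{\mu_1,\mu_2}\Big(\frac{\mu\mu_1\mu_2}{\mu_{\min}}\Big)^{1/2}\lessapprox X^2\Lambda T^{5/4-2\delta}\lessapprox X^2T^{3/4-2\delta}.$$

*The term $AW$.* Use (3.3), Lemma 5.2 with $y=\chi_zW^{\mu_2}_\pm$, and (5.5). The contribution is
$$\lessapprox\Lambda\|g\|_{L^2(I_T)}XT^{3/4-\delta/2}\lessapprox X^2T^{3/4-3\delta/2}.$$

*The term $V^{\rm big}\underline\Phi$.* By (3.2), (3.3) and (5.1), the contribution is
$$\lesssim\Lambda^{3/4}\|V^{\rm big}\|_{\ell^6L^2_xL^\infty_t}\,T^{1/4}\|\underline\Phi\|_{\ell^6L^4}\lessapprox X^2T^{3/4-3\delta/4}.$$

Thus (B3) holds with constant $CX^2$.

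## 7. The solenoidal part

On $I_T$ let $\omega=\operatorname{curl}\underline v$, so that $\|\omega\|_{L^\infty L^6}\lessapprox XT^{-3/4}$. Then
$$(\partial_t-\nu\Delta)\Pi v=-\mathbb P(\omega\times\underline u)+E, \tag{7.1}$$
where
$$E=-\Pi\mathbb P\big(u\cdot\nabla u-\underline u\cdot\nabla\underline u+b(a)\mathcal A\overline u+b(a)\mathcal A\underline u\big).$$

Put $\|f\|_*=\|f\|_3+T^{1/4}\|f\|_6$. If $f$ has frequency $\lesssim\Lambda$, then $\|f\|_*\lessapprox\|f\|_3$.

By (2.1), the terms of $E$ containing $\overline u$ contribute $O(X^2T^{-7})$ to $\int_{I_T}\|E\|_*$. For the last term, put $b(a)$ in $L^2L^6$ and $\mathcal A\underline u$ in $L^2L^6$ or $L^2L^\infty$. This gives
$$\int_{I_T}\|E\|_*\,dt\lessapprox X^2\Lambda^2T^{1-2\delta}\lessapprox X^2T^{-2\delta}.$$

Define the acoustic displacement
$$\zeta=\sum_{1/T<\mu\le\Lambda}\nabla(-\Delta)^{-1}a_\mu.$$
By (5.8),
$$\|\zeta\|_{L^\infty L^6}\lessapprox XT^{5/8},\qquad\|\zeta\|_{L^2L^\infty}\lessapprox XT^{3/4-\delta}.$$
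The mass equation gives $\mathbb Q\underline u=\partial_t\zeta+Z'+\Gamma$. Therefore
$$\omega\times\mathbb Q\underline u=\partial_tB+R,\qquad B=\omega\times\zeta,\qquad R=\omega\times(Z'+\Gamma)-\partial_t\omega\times\zeta.$$
We have $\|B\|_{L^\infty L^3}+\|\Delta B\|_{L^1L^3}\lessapprox X^2T^{-1/8}$.

Compute $\partial_t\omega$ from (7.1). The five resulting terms of $R$ are bounded in $L^1L^3$ by
$$\begin{aligned}
\|\omega\|_{L^\infty L^6}\|Z\|_{L^1L^6}&\lessapprox X^2T^{-1/4},\\
\|\omega\|_{L^2L^\infty}\|\Gamma\|_{L^2L^3}&\lessapprox X^2T^{-2\delta},\\
\|\Delta\omega\|_{L^1L^6}\|\zeta\|_{L^\infty L^6}&\lessapprox X^2T^{-1/8},\\
\Lambda\|\omega\|_{L^\infty L^6}\|\underline u\|_{L^2L^6}\|\zeta\|_{L^2L^\infty}&\lessapprox X^2T^{-2\delta},\\
\Lambda\|E\|_{L^1L^3}\|\zeta\|_{L^\infty L^\infty}&\lessapprox X^2T^{-1/8}.
\end{aligned}$$

On $I_T$ the equation for $w$ is now
$$(\partial_t-\nu\Delta)w=-\mathbb P\operatorname{div}(\underline v\otimes\underline v)-\mathbb P(\partial_tB+R)+E.$$
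Apply Duhamel's formula from time $T_0$, and integrate $\partial_tB$ by parts on each block.

The terms $B,R,E$ from $I_T$ contribute $O(X^2T^{-\delta})$ to $\|w(t)\|_3+t^{1/4}\|w(t)\|_6$. For $t\le2T$ this follows from the bounds in $\|\cdot\|_*$. For $t>2T$ it follows from $L^3\to L^6$ heat smoothing. These contributions are summable in $T$.

By (5.2), the remaining term contributes
$$\lesssim X^2\int_0^t(t-\tau)^{-1/2-\beta}\tau^{-1/2}d\tau\lesssim X^2t^{-\beta},$$
with $\beta=0$ in $L^3$ and $\beta=\frac14$ in $L^6$. So (B4) holds with constant $C(T_0)\varepsilon+CX^2$.

## 8. Frequencies above the diffusive scale

We now improve (B5). Replace $K$ and $b$ by Taylor polynomials, so that $\mathcal G$ becomes a sum $\mathcal G_n$ of multilinear terms of degrees $2,\dots,n$, where $n=300$.

By (2.1), (5.2), (5.9), (5.10) and the tame product estimate, the following bounds hold in $L^1B^{s-1}$ on every unit interval in $J_T$:

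- **(i)** $\mathcal G(U)-\mathcal G_n(U)=O(XT^{-20})$.
- **(ii)** Consider a term of $\mathcal G_n$ whose arguments are smooth frequency projections of $\underline U$ or $\overline U$. It is $O(XT^{-10-1/9})$ if one argument comes from $\overline U$. It is $O(XT^{-20})$ if at least two do.

### 8.1. Intermediate frequencies

Let $C_1=2^{20}$, $k_*=\lceil100/\eta\rceil$ and $\lambda_0=C_1^{-k_*-2}$. We claim that
$$\|P_\lambda U(t)\|_p\lesssim XT^{-17}\qquad(\Lambda/8\le\lambda\le\lambda_0,\ \ t\in J_T,\ \ t\ge T/3). \tag{8.1}$$
Fix such a $\lambda$. For $1\le k\le k_*$ define nested frequency bands and time intervals by
$$\mathsf P_k=P_{\le\lambda C_1^k}-P_{\le\lambda C_1^{-k}},\qquad U_k=\mathsf P_kU,\qquad J^k=\Big[\frac T3-\frac{kT}{12k_*},\ \min(T,t_*)\Big].$$
All these bands have frequency $\sim\lambda$, with constants depending on $\eta$.

**Short intervals.** Call $J$ *short* if $|J|\le\lambda^{-2}$ and $\lambda\|g\|_{L^2(J)}\le T^{-\delta/2}$. Any interval of length at most $\lambda^{-2}$ splits into at most
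$$1+\lambda T^\delta\|g\|_4^2\lesssim\lambda/\Lambda \tag{8.2}$$
short intervals.

Define $S(J)$ and $N(J)$ as in §3, using the unitary group $e^{t\mathcal H}$. The symbol of $\mathcal H$ has eigenvalues $0$ and $\pm i|\xi|$, with orthogonal eigenprojections. Let $J\subset J_T$ be short, let $y,\tilde y$ have frequency $\sim\lambda$, and let $\mathsf P$ project to frequencies $\sim\lambda$. Lemma 5.2 and Young's inequality give
$$\begin{aligned}\|\mathsf P(Ay)\|_{N(J)}&\lesssim\lambda^{-1}T^{-\delta/2}\|y\|_{S(J)},\\ \Big|\int_J\langle Ay,\tilde y\rangle\,dt\Big|&\lesssim\lambda^{-1}T^{-\delta/2}\|y\|_{S(J)}\|\tilde y\|_{S(J)}.\end{aligned} \tag{8.3}$$
Here $Ay$ denotes any constant-coefficient bilinear expression. The same bounds hold for spatial translates of $A$.

Put
$$e_k=\Big\|\sup_{J\subset J^k\text{ short}}\|\chi_zU_k\|_{S(J)}\Big\|_{L^p(dz/T^3)}.$$
The equation gives $\|U_k\|_{W^{1,1}(J_T;L^p)}\lesssim XT^2$, so $e_k\lesssim XT^3$. We will prove
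$$e_k\lesssim T^{-\eta/4}e_{k+1}+XT^{-17}\qquad(k<k_*). \tag{8.4}$$
Iterating gives $e_1\lesssim XT^{-17}$, and (8.1) follows from Bernstein's inequality.

**The localized equation.** Write $U=U^{\rm lo}+U_{k+1}+U^{\rm hi}$, according to the frequencies below and above the band.

By Fourier support, $\mathsf P_k\mathcal G_n(U^{\rm lo})=0$. The operator $\mathsf P_k$ also annihilates terms with one argument $U^{\rm hi}$ and all other arguments coming from $\underline U$. So by (i) and (ii),
$$\mathsf P_k\mathcal G(U)=\mathsf P_k\big[\mathcal G_n(U^{\rm lo}+U_{k+1})-\mathcal G_n(U^{\rm lo})\big]+O(XT^{-18})\quad\text{in }\ell^pL^1(J_T;L^2).$$

Let $\mathcal Q$ be the symmetric bilinear form with
$$\mathcal Q(U,U)=-(\operatorname{div}(au),\ u\cdot\nabla u+\kappa a\nabla a).$$
Its contribution to the bracket is $2\mathcal Q(\mathsf P'U,U_{k+1})$, where $\mathsf P'U=U^{\rm lo}+\frac12U_{k+1}$. Put $\mathbf A=\mathsf P'A$ and retain the term $2\mathcal Q(\mathbf A,U_{k+1})$.

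Every other term is a coefficient times $U_{k+1}$, if we count a factor $\lambda$ for each derivative. For $|J|\le\lambda^{-2}$, §5 gives the following bounds for the coefficients in $\ell^\infty L^1(J;L^\infty)$:

| Source | Bound |
|---|---|
| $\underline v$, $Z$, $\overline U$ in $\mathcal Q$ | $\lesssim\lambda^{-1}\Lambda^{1/2}T^{-1/4}\lesssim T^{-\eta/2}$ |
| $W$, $\Gamma$ in $\mathcal Q$ | $\lesssim\lVert(W,\Gamma)\rVert_{\ell^\infty L^2L^\infty}\lessapprox T^{-\delta/2}$ |
| higher pressure terms | $\lesssim\lVert\Pi U\rVert^2_{L^4L^\infty}\lessapprox T^{-2\delta}$ |
| viscous terms | $\lesssim\lVert\Pi U\rVert_{L^\infty L^\infty}\lesssim T^{-1/9}$ |
| commutators with $\chi_z$ | $\lesssim T^{-1}\lambda^{-2}\lesssim T^{-2\eta}$ |

Define
$$\mathcal My=\big(\mathbf A'\cdot\nabla y^0+\mathbf A^0\operatorname{div}y',\ \ \mathbf A'\cdot\nabla y'+\kappa\mathbf A^0\nabla y^0\big).$$
Then $2\mathsf P_k\mathcal Q(\mathbf A,U_{k+1})+\mathcal MU_k$ consists of the commutator $-[\mathsf P_k,\mathcal M]U_{k+1}$ and terms $\mathsf P_k(\nabla\mathbf A\,U_{k+1})$. Apply the mean value formula to the commutator, and recall that $A$ has frequency at most $2\Lambda$. The sum of these terms equals $\Lambda\mathcal T$, where
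$$\mathcal T=\int A(\cdot-h_1)\,U_{k+1}(\cdot-h_2)\,d\varpi(h_1,h_2)$$
and $\varpi$ is a time-independent tensor-valued measure of mass $O(1)$.

Thus $y=\chi_zU_k$ satisfies, on $J^{k+1}$,
$$\partial_ty=\mathcal Ly-\mathcal My+\Lambda\chi_z\mathcal T+R_z. \tag{8.5}$$
Use the table, the identity $U_k=\mathsf P_kU_{k+1}$ and Minkowski's inequality. They give a function $m(z)$ with $\|m\|_{L^p(dz/T^3)}\lesssim e_{k+1}+XT^{-17}$ such that, for $J\subset J^{k+1}$,
$$\|y\|_{S(J)}+\int\|\chi_{z-h_2}U_{k+1}\|_{S(J)}\,d|\varpi|\le m(z)\qquad(J\text{ short}),$$
$$\|R_z\|_{L^1(J;L^2)}\le T^{-\eta/2}m(z)\qquad(|J|\le\lambda^{-2}).$$

**The energy estimate.** Let
$$\mathcal E=\tfrac12\|y\|_2^2+\langle y',\nabla y^0\rangle+\tfrac{\kappa-1}2\int\mathbf A^0(y^0)^2\,dx\ \sim\ \|y\|_2^2.$$
The operator $\mathcal L$ contributes to the derivative of the first two terms the quantity
$$-\nu\|\nabla\mathbb Py'\|_2^2-\|\operatorname{div}y'\|_2^2-\|\nabla y^0\|_2^2+2\langle\nabla\operatorname{div}y',\nabla y^0\rangle\le-c\lambda^2\mathcal E,$$
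because $y$ has frequency at most $\frac14$. Next,
$$-\langle\mathcal My,y\rangle=\int\Big(\tfrac12\operatorname{div}\mathbf A'\,|y|^2+\kappa y^0y'\cdot\nabla\mathbf A^0+(\kappa-1)\mathbf A^0y^0\operatorname{div}y'\Big)dx.$$
The last summand cancels the contribution of $\mathcal L$ to the third term of $\mathcal E$. Recall also that $\partial_t\mathbf A^0=-\operatorname{div}\mathbf A'$.

Hence $\frac d{dt}\mathcal E+c\lambda^2\mathcal E\le\Theta_1+\Theta_2$. Here $\Theta_1$ is the sum of $\Lambda\langle\chi_z\mathcal T,y\rangle$ and terms of the form $\langle\nabla\mathbf A\,y,y\rangle$, and
$$0\le\Theta_2\lesssim\big(\lambda\|A\|_\infty^2+\lambda^2\|A\|_\infty\big)m^2+\|R_z\|_2\,m.$$

Let $|J|\le\lambda^{-2}$. By (4.2) and (5.4), $\|A\|_{L^4L^\infty}\lessapprox T^{-\delta}$ and $\|A\|_{L^\infty L^\infty}\lesssim T^{-1/9}$. So $\int_J\Theta_2\lesssim T^{-\eta/2}m^2$. By (8.2) and (8.3),
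$$\Big|\int_J\Theta_1\,dt\Big|\lesssim\frac\lambda\Lambda\cdot\frac\Lambda\lambda\,T^{-\delta/2}m^2=T^{-\delta/2}m^2.$$

Multiply the differential inequality by its exponential integrating factor, and integrate by parts on consecutive intervals of length $\lambda^{-2}$. Since $\lambda^2T\gtrsim T^{2\eta}$, the value of $\mathcal E$ at the start of $J^{k+1}$ is negligible on $J^k$. We obtain
$$\sup_{J^k}\|y\|_2\lesssim T^{-\eta/4}m.$$

Finally, project (8.5) to the frequency band of $y$ and use (8.3). For every short $J\subset J^k$,
$$\|y\|_{S(J)}\lesssim(1+\lambda^2|J|)\sup_J\|y\|_2+(T^{-\delta/2}+T^{-\eta/2})m\lesssim T^{-\eta/4}m.$$
This proves (8.4), and hence (8.1).

### 8.2. Frequencies above $\lambda_0$

We show that
$$\|P_{>\lambda_0}U\|_{Y(t)}\lesssim XT^{-10-1/9}\qquad(t\in I_T). \tag{8.6}$$
For $\mu>\lambda_0$ and $T_0$ large, $P_\mu\mathcal G_n(\underline U)=0$.

On any fixed range $\lambda_0<\mu\le\lambda_1$, the spectrum of the symbol of $\mathcal L$ lies in a compact subset of the open left half-plane. So $\|e^{t\mathcal L}P_\mu\|_{p\to p}\lesssim e^{-ct}$. Duhamel's formula from time $T/4$, with (i) and (ii), proves the bound for this range.

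For $\mu>\lambda_1$ use the effective velocity $u^\sharp_\mu=u_\mu+\frac12\nabla(-\Delta)^{-1}a_\mu$. The equations become
$$\partial_ta_\mu+u\cdot\nabla a_\mu+\tfrac12a_\mu=-\operatorname{div}u^\sharp_\mu+f^\mu,$$
$$\partial_tu^\sharp_\mu-\mathcal Au^\sharp_\mu=\tfrac12\mathbb Qu_\mu+G^\mu,$$
where
$$f^\mu=[u\cdot\nabla,P_\mu]\overline a-P_\mu(\overline u\cdot\nabla\underline a+a\operatorname{div}\overline u+\overline a\operatorname{div}\underline u),\qquad G^\mu=P_\mu\big(\mathcal G(U)'+\tfrac12\mathbb Q(au)\big).$$

Put $\phi_\mu=\|f^\mu\|_p+\|\nabla u\|_\infty\|a_\mu\|_p+\mu^{-1}\|G^\mu\|_p$. Since $0<s<1$, the commutator estimate [BCD, §2.10] gives
$$\sum_\mu\mu^s\|[u\cdot\nabla,P_\mu]\overline a\|_p\lesssim\|\nabla u\|_\infty\|\overline a\|_{B^s}.$$
With (2.1), (i) and (ii), we get $\sum_\mu\mu^s\int\phi_\mu\lesssim XT^{-10-1/9}$ on each unit interval in $J_T$.

Let $\alpha=\|a_\mu\|_p$ and $\beta=\mu^{-1}\|u^\sharp_\mu\|_p$. Take time norms on $[T/4,t]$ with the weight $e^{(\tau-t)/4}$. The $L^p$ transport and heat estimates give
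$$\|\alpha\|_{L^\infty\cap L^1}\lesssim\mu^2\|\beta\|_{L^1}+d_\mu,\qquad\|\beta\|_{L^\infty}+\mu^2\|\beta\|_{L^1}\lesssim\|\beta\|_{L^1}+\mu^{-2}\|\alpha\|_{L^1}+d_\mu,$$
where $d_\mu=e^{-T/16}(\alpha+\beta)(T/4)+\|\phi_\mu\|_{L^1}$. If $\lambda_1$ is large, both left-hand sides are $\lesssim d_\mu$. Multiplying by $\mu^s$ and summing proves (8.6).

For $t\in I_T$ we have $\Lambda_*(t)\ge\Lambda/8$. So (8.1) and (8.6) give (B5) for $t>T_0$ with constant $CT_0^{-1/9}X$. Together with (5.10), §6 and §7, this proves Proposition 5.1. ∎

## 9. Proof of the theorem

Let $5\le p<6$. Fix $T_0$ large enough that $CT_0^{-1/9}\le\frac14$, and then take $\varepsilon_0$ small. Proposition 5.1 and the continuity of $X$ give $X(t_*)\le C\varepsilon$ for all $t_*<T_{\max}$.

By (5.2) and (5.10), $a$ stays small in $\dot B^s_{p,1}$. By (5.2) and (5.9), the integral in Lemma 2.1 stays bounded on bounded time intervals. Hence $T_{\max}=\infty$. The decay estimate follows from (5.2) and (5.10).

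Now let the exponent in the theorem be $q\in[2,5)$. By Besov embedding, the hypothesis holds with exponent $5$, which gives a global solution with the stated decay. By uniqueness, the maximal $E_q$ solution coincides with it. Lemma 2.1 with $p=5$ shows that the $E_q$ solution is global.

Uniqueness is that of [D2]. Continuous dependence on $[0,T]$ follows by iterating the local continuity theorem [GYZ, DLLY] along the compact trajectory $U([0,T])\subset\mathbb X_p$. ∎
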